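\documentclass[12pt,letterpaper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=2.3cm]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}[definition]{Example}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\ones}{\mathbf 1}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Symb}{Symb}
\DeclareMathOperator{\diag}{diag}

\title{Schur-Lorentzian Functions and Log-Concavity of Littlewood--Richardson Coefficients}
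\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Littlewood--Richardson coefficient $c^\nu_{\lambda\mu}$ is log-concave along every root direction, jointly in $\lambda$, $\mu$ and $\nu$. Thus Okounkov's log-concavity conjecture, which is false in general, holds in every direction that changes two parts by one box each. The inequality comes from a Lorentzian property of Schur expansions, defined by Hessians on Young's lattice. The Schubert numbers of any irreducible projective variety mapping to a product of Grassmannians have this property. It is preserved by the involution $\omega$, by products and coproducts, and by Hall inner products with skew Schur functions. The closure results rest on an elementary contraction theorem, which also gives a proof without algebraic geometry that normalized skew Schur polynomials are Lorentzian. We end with a negative answer to a question of Coskun and Ross.
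\end{abstract}

\section{Introduction}

Lorentzian polynomials \cite{BH,ALOV} reduce many log-concavity problems to the signatures of small symmetric matrices. One source of such problems is representation theory. Okounkov \cite{Ok} conjectured that the tensor product multiplicities of $\GL_n$, the Littlewood--Richardson coefficients $c^\nu_{\lambda\mu}$, form a log-concave function of $(\lambda,\mu,\nu)$. Chindris, Derksen and Weyman \cite{CDW} found counterexamples, leaving the question of how much of the conjecture is true.

Huh, Matherne, M\'esz\'aros and St.~Dizier \cite{HMMS} recovered one case. They showed by algebraic geometry that normalized Schur polynomials are Lorentzian, so that Kostka numbers are log-concave along the root directions $e_i-e_j$. Nguyen-Dang \cite{ND} and Zhang \cite{Zh} extended this to skew Schur polynomials, and Nguyen-Dang and Wang \cite{NDW} to key and Schubert polynomials. These theorems concern coefficients of monomials. They reach $c^\nu_{\lambda\mu}$ when the rows of $\nu/\lambda$ being varied are far from each other and from the remaining rows.

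Less is known about coefficients of Schur functions. Partial sums of two-row Littlewood--Richardson coefficients are log-concave \cite{ND}. Coskun and Ross \cite{CR} found the log-concavity conditions on the Schubert coefficients of irreducible subvarieties of $\Gr(2,n)$, and of subvarieties of dimension or codimension three in any Grassmannian. Ross and Toma \cite{RT} and Li \cite{Li} proved Hodge index inequalities in which a Schur or Schubert class is fixed or twisted by divisors. A different consequence of Okounkov's conjecture, in which $\lambda$ and $\mu$ move toward one another, is established in \cite{LPP,Sp}.

Our starting point is the study of Lorentzian symmetric functions by Chin and Qin \cite{CQ}. They gave a combinatorial proof of the theorem of \cite{HMMS} for two-column shapes, and considered a route to the general case through the Hall inner product. They found that this route is blocked: neither that inner product nor the involution $\omega$ respects the Lorentzian conditions on monomial coefficients.

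In this paper we place the Lorentzian condition on the Schur coefficients, and call the resulting functions \emph{Schur-Lorentzian}. Our main application is the following inequality (Theorem~\ref{thm:okounkov}). If $(\alpha,\beta,\gamma)\in\ZZ^{3n}$ has two nonzero entries, each equal to $\pm1$, then
\begin{equation}\label{eq:main}
\bigl(c^{\nu}_{\lambda,\mu}\bigr)^2\ \ge\ c^{\nu+\gamma}_{\lambda+\alpha,\,\mu+\beta}\;c^{\nu-\gamma}_{\lambda-\alpha,\,\mu-\beta}
\end{equation}
for all partitions $\lambda,\mu,\nu$ with at most $n$ parts. The two entries may belong to the same partition or to different ones.

In Section~\ref{sec:general} we develop the general theory, which contains that of Lorentzian polynomials as the one-row case. Its central result is that the class is closed under contraction of tensor factors (Theorem~\ref{thm:trace}). In Section~\ref{sec:LR} we show that irreducible varieties mapping to Grassmannians produce Schur-Lorentzian functions (Theorem~\ref{thm:geometry}). This gives \eqref{eq:main} and its analogue in quantum cohomology. Combined with contraction, it shows that the standard operations on symmetric functions preserve the class, including the two that fail in \cite{CQ} (Theorem~\ref{thm:operations}).

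In Section~\ref{sec:pieri} we return to normalized skew Schur polynomials and prove that they are Lorentzian using only the Pieri rule and linear algebra. We know of no earlier proof of this kind, even for straight shapes. Finally, Section~\ref{sec:nonresults} records the limits of the theory and answers a duality question from \cite{CR}.

\section{Background and Notation}

\subsection{Lorentzian Polynomials}

We identify a real symmetric matrix $Q$ with its bilinear form, and write $Q(v)=Q(v,v)$. We say that $Q$ has \emph{Lorentzian signature} if it has at most one positive eigenvalue. This property survives limits, pullbacks along linear maps, and subtraction of positive semidefinite forms. It holds whenever $Q\le0$ on a hyperplane, and in particular for a product of two linear forms.

\begin{definition}\label{def:lor}
A homogeneous polynomial $p$ of degree $d$ with nonnegative coefficients is \emph{Lorentzian} if no derivative $\partial^\alpha p$ with $|\alpha|\le d-2$ is a sum of two nonzero polynomials in disjoint variables, and the Hessian of $\partial^\alpha p$ has Lorentzian signature whenever $|\alpha|=d-2$.
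\end{definition}

This is the definition used in \cite{CQ}. It agrees with the original one by \cite[Theorem 3.2]{ALOV} and \cite[Theorem 2.30]{BH}. The \emph{normalization} $N$ is the linear map $x^\alpha\mapsto x^\alpha/\alpha!$. We will use some standard linear algebra.

\begin{lemma}\label{lem:linear}
Let $Q$ be a symmetric bilinear form with at most $r$ positive eigenvalues.
\begin{enumerate}[(a)]
\item If $Q\ge0$ on a subspace of dimension greater than $r$, then that subspace contains a vector $u\ne0$ with $Q(u,\cdot)=0$.
\item If $r=1$, $Q(u)\ge0$, $Q(v)\ge0$ and $Q(u,v)=0$, then $Q(u,\cdot)$ and $Q(v,\cdot)$ are linearly dependent.
\item If $r=1$, $Q(u)\ge0$ and $Q(u,\cdot)\ne0$, then $Q\le0$ on the kernel of $Q(u,\cdot)$. If moreover $Q(u)>0$, then $Q(u)Q(v)\le Q(u,v)^2$ for all $v$.
\end{enumerate}
\end{lemma}
\begin{proof}
The subspace in (a) contains a nonzero combination $u$ of eigenvectors with nonpositive eigenvalues, and $Q(u)\ge0$ forces the eigenvalues involved to vanish. Part (b) follows from (a). In (c), if $Q(u,v)=0$ and $Q(v)>0$, then (b) makes $Q(v,\cdot)$ a multiple of $Q(u,\cdot)$, and evaluating at $v$ gives a contradiction. For the last claim, project $v$ onto the kernel along $u$.
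\end{proof}

\subsection{Partitions}

A \emph{shape} is an $m$-tuple of partitions, regarded as a set of boxes in $m$ disjoint quadrants. Within a quadrant we put $(i,j)\le(i',j')$ if $i\le i'$ and $j\le j'$. Boxes in different quadrants are incomparable. The shapes are then the finite order ideals. Diagrams are drawn in English notation.

Let $A(\kappa)$ and $R(\kappa)$ be the sets of addable and removable boxes of a shape $\kappa$. For $a\in A(\kappa)$, put
\[A(\kappa,a)=A(\kappa+a)\setminus A(\kappa)=\{c\in A(\kappa+a):c>a\}.\]
These are the boxes that complete $a$ to a horizontal or vertical domino addable to $\kappa$. Every shape satisfies $|A(\kappa)|-|R(\kappa)|=m$. Comparing this for $\kappa$ and $\kappa+a$ gives
\begin{equation}\label{eq:two}
|A(\kappa,a)|+|\{b\in R(\kappa):b<a\}|=2.
\end{equation}
If a partition $\lambda$ lies in a rectangle $\Pi=(w^n)$, its complement is $\lambda^\vee=(w-\lambda_n,\dots,w-\lambda_1)$.

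\subsection{Symmetric Functions}

Let $\Lambda$ be the ring of symmetric functions over $\RR$. The elements $s_\lambda=s_{\lambda^1}\otimes\dots\otimes s_{\lambda^m}$, indexed by shapes, form a basis of $\Lambda^{\otimes m}$. For homogeneous $f$ we write $f=\sum f(\lambda)s_\lambda$ and $\supp f=\{\lambda:f(\lambda)\ne0\}$. We say that $f$ has \emph{full support} if $f(\lambda)>0$ for every shape of size $\deg f$. The down and up operators are
\[Df(\kappa)=\sum_{a\in A(\kappa)}f(\kappa+a),\qquad Uf(\kappa)=\sum_{b\in R(\kappa)}f(\kappa-b).\]
They satisfy the familiar relation $DU-UD=m$.

\section{General Theory on Schur-Lorentzian Functions}\label{sec:general}

\begin{definition}\label{def:SL}
Let $f\in\Lambda^{\otimes m}$ be homogeneous of degree $d$. Its \emph{Hessian} at a shape $\kappa$ of size $d-2$ is the symmetric matrix $H_\kappa(f)$, indexed by $A(\kappa)$, with entries
\[H_\kappa(f)_{ab}=f(\kappa+a+b)\quad(a\ne b),\qquad H_\kappa(f)_{aa}=\sum_{c\in A(\kappa,a)}f(\kappa+a+c).\]
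We call $f$ \emph{Schur-Lorentzian} if all $f(\lambda)\ge0$ and $H_\kappa(D^jf)$ has Lorentzian signature whenever $j\ge0$ and $|\kappa|=d-2-j$.
\end{definition}

Matrices with this kind of diagonal occur in the combinatorial atlas of Chan and Pak for linear extensions \cite{CP}. Note that row $a$ of $H_\kappa(f)$ sums to $Df(\kappa+a)$. For $v\in\RR^{A(\kappa)}$, define $T_av\in\RR^{A(\kappa+a)}$ by $(T_av)_c=v_c$ if $c\in A(\kappa)$, and $(T_av)_c=v_a$ otherwise. Then
\begin{equation}\label{eq:paths}
\bigl(H_\kappa(f)\,v\bigr)_a=\sum_{c\in A(\kappa+a)}f(\kappa+a+c)\,(T_av)_c.
\end{equation}

The Schur-Lorentzian functions of a given degree form a closed set containing $0$. The class is clearly preserved by $D$, by positive scalars and by permutations of the tensor factors. It is also preserved by applying $\omega$ to any one factor, because transposing a quadrant is an automorphism of the poset of boxes.

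\subsection{A Local Criterion}

Let $G_\kappa(f)$ be the following graph. Its vertices are the $a\in A(\kappa)$ such that $\kappa+a$ is contained in a member of $\supp f$. Two vertices $a,b$ are adjacent if $\kappa+a+b$ is contained in a member of $\supp f$. We count the empty graph as connected.

\begin{theorem}\label{thm:local}
Let $f$ be homogeneous of degree $d$ with all $f(\lambda)\ge0$. Then $f$ is Schur-Lorentzian if and only if
\begin{enumerate}
\item[(S)] $G_\kappa(f)$ is connected whenever $|\kappa|\le d-2$, and
\item[(H)] $H_\kappa(f)$ has Lorentzian signature whenever $|\kappa|=d-2$.
\end{enumerate}
The case $|\kappa|=d-2$ of (S) follows from (H).
\end{theorem}

The proof adapts the local-to-global argument of \cite{ALOV,SvH,CP}.

\begin{proof}
The graph $G_\kappa(f)$ records the nonzero rows and the nonzero off-diagonal entries of the nonnegative matrix $H_\kappa(D^{d-2-|\kappa|}f)$. The indicator vectors of two components would span a positive definite plane. This proves necessity and the last sentence.

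Conversely, assume (S) and (H). Then $Df$ satisfies (S), and by induction it suffices to show that $M=H_\kappa(Df)$ has Lorentzian signature when $|\kappa|=d-3$. Write $M_a=H_{\kappa+a}(f)$. We claim that
\begin{equation}\label{eq:pullback}
M(v)\le\sum_{a\in A(\kappa)}M_a(T_av).
\end{equation}
The coefficient of $f(\lambda)$ on each side depends only on the poset $\lambda/\kappa=\{a,b,c\}$, and the claim follows from this table.
\[\begin{array}{c|ccccc}
\text{relations}&\text{none}&a<b&a<b<c&a<b,\ a<c&a<c,\ b<c\\\hline
\text{left}&2(v_av_b+v_av_c+v_bv_c)&v_a^2+2v_av_c&v_a^2&2v_a^2&2v_av_b\\
\text{right}&2(v_av_b+v_av_c+v_bv_c)&v_a^2+2v_av_c&v_a^2&2v_a^2&v_a^2+v_b^2
\end{array}\]

By \eqref{eq:paths} we have $(Mv)_a=M_a(T_av,\ones)$. In particular, row $a$ of $M$ has sum $r_a=M_a(\ones)$. If $r_a=0$, then both this row and $M_a$ vanish, and we discard the index $a$. Lemma~\ref{lem:linear}(c) and \eqref{eq:pullback} give
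\[M(v)\le\sum_a (Mv)_a^2/r_a.\]
The stochastic matrix $\diag(r)^{-1}M$ is similar to a symmetric matrix congruent to $M$. Substituting an eigenvector into the last inequality shows that each eigenvalue $t$ satisfies $t\le t^2$, so $t\le0$ or $t=1$. By (S) and the Perron--Frobenius theorem, the eigenvalue $1$ is simple. Hence $M$ has Lorentzian signature.
\end{proof}

\begin{example}\label{ex:basic}
\begin{enumerate}[(a)]
\item Every $s_\lambda$ is Schur-Lorentzian. Its graphs are complete, and its nonzero Hessians are the forms $v_a^2$ and $2v_av_b$.
\item The function $\sum_\alpha c_\alpha\,s_{(\alpha_1)}\otimes\dots\otimes s_{(\alpha_m)}$ is Schur-Lorentzian if and only if $\sum_\alpha c_\alpha x^\alpha/\alpha!$ is Lorentzian. Indeed, (S) and (H) become the two conditions of Definition~\ref{def:lor}.
\item The cubic $as_3+bs_{21}+cs_{111}$ is Schur-Lorentzian if and only if $a,b,c\ge0$ and $b^2\ge ac$. This is the inequality that governs irreducible threefolds in Grassmannians \cite{CR}.
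\item The quartic $s_4+s_{31}+s_{22}+s_{211}$ is not Schur-Lorentzian. Its Hessian at $(2)$ is $\left(\begin{smallmatrix}1&1\\1&2\end{smallmatrix}\right)$.
\end{enumerate}
\end{example}

\begin{lemma}\label{lem:restrict}
If $f$ is Schur-Lorentzian and $\beta$ is a shape, then $\sum_{\lambda\subseteq\beta}f(\lambda)s_\lambda$ and $\sum_{\lambda\supseteq\beta}f(\lambda)s_\lambda$ are Schur-Lorentzian.
\end{lemma}
\begin{proof}
For $0<\epsilon<1$, put $f_\epsilon(\lambda)=\epsilon^{|\lambda\setminus\beta|}f(\lambda)$. This function has the same support as $f$. Let $w_a=1$ for $a\in\beta$ and $w_a=\epsilon$ otherwise, so that $w_c\le w_a$ when $c>a$. Up to a positive scalar, $H_\kappa(f_\epsilon)$ is obtained from $\diag(w)H_\kappa(f)\diag(w)$ by decreasing diagonal entries. Thus $f_\epsilon$ satisfies (S) and (H). The two functions in the statement are the limits of $f_\epsilon$ and $\epsilon^{|\beta|-\deg f}f_\epsilon$ as $\epsilon\to0$.
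\end{proof}

In the next statement we identify a shape with its vector of row lengths, and extend $f$ by zero to integer vectors that are not shapes.

\begin{corollary}\label{cor:roots}
Let $f$ be Schur-Lorentzian, and let $i\ne j$ be two rows, in the same quadrant or not. For every $\lambda$, the sequence $t\mapsto f(\lambda+t(e_i-e_j))$ is log-concave and has no internal zeros.
\end{corollary}
\begin{proof}
Suppose that $\alpha$ and $\beta=\alpha+l(e_i-e_j)$ lie in $\supp f$, where $l\ge2$, and put $\kappa=\alpha\cap\beta$. By Lemma~\ref{lem:restrict} we may assume that $f$ is supported on shapes between $\kappa$ and $\alpha\cup\beta$. Its support then lies on the segment from $\alpha$ to $\beta$. If $f$ vanished at all interior points of this segment, $G_\kappa(f)$ would consist of two nonadjacent vertices. So there are no internal zeros. If $l=2$, the nonzero rows and columns of $H_\kappa(f)$ form a $2\times2$ matrix with determinant $f(\alpha)f(\beta)-f(\frac{\alpha+\beta}2)^2$. This must be nonpositive.
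\end{proof}

\begin{lemma}\label{lem:tensor}
If $f$ and $g$ are Schur-Lorentzian, then so is $f\otimes g$.
\end{lemma}
\begin{proof}
We have $D^j(f\otimes g)=\sum_i\binom ji D^if\otimes D^{j-i}g$. Consider its Hessian at $(\kappa,\kappa')$, and put $p=\deg f-|\kappa|$. Let
\[n=D^pf(\kappa),\qquad \ell(v)=\sum_aD^{p-1}f(\kappa+a)\,v_a,\qquad Q=H_\kappa(D^{p-2}f),\]
where negative powers of $D$ are read as zero. Define $n',\ell',Q'$ in the same way from $g$ and $\kappa'$. The Hessian is the form
\[\tbinom j{p-2}n'Q(v)+2\tbinom j{p-1}\ell(v)\ell'(v')+\tbinom jp nQ'(v'),\]
which vanishes unless $n,n'>0$. In that case put $x=\ell(v)/n$ and $y=\ell'(v')/n'$. By Lemma~\ref{lem:linear}(c) with $u=\ones$, the Hessian is at most $nn'\bigl[\binom j{p-2}x^2+2\binom j{p-1}xy+\binom jp y^2\bigr]$. This form has Lorentzian signature because binomial coefficients are log-concave.
\end{proof}

\subsection{Approximation by Functions of Full Support}

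The contraction theorem will be proved for functions of full support, so we need to know that these are dense. The operator below plays the role of the Nuij-type homotopy in \cite{BH}.

\begin{theorem}\label{thm:dense}
For $\epsilon>0$, the operator $1+\epsilon UD$ preserves Schur-Lorentzian functions. Every Schur-Lorentzian function is a limit of Schur-Lorentzian functions of full support.
\end{theorem}
\begin{proof}
Any two shapes of size $d$ are joined by at most $d$ moves, each removing one box and adding one. Hence $(1+\epsilon UD)^df$ has full support if $f\ne0$ is Schur-Lorentzian of degree $d$, and the second assertion follows from the first. (For $f=0$, scale down any example of full support.)

Since $D^j(1+\epsilon UD)=(1+\epsilon jm+\epsilon UD)D^j$, it is enough to prove the following: if $g$ is Schur-Lorentzian, $\gamma\ge0$ and $|\kappa|=\deg g-2$, then $H_\kappa(\gamma g+UDg)$ has Lorentzian signature.

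Put $h=Dg$, $h_a=h(\kappa+a)$ and $\ell(v)=\sum_ah_av_a=H_\kappa(g)(v,\ones)$. For $b\in R(\kappa)$, let $K_b$ be the principal submatrix of $H_{\kappa-b}(h)$ on the set
\[A(\kappa-b)\setminus\{b\}=\{a\in A(\kappa):a\not>b\},\]
extended by zero to $A(\kappa)$. We expand the entries of $H_\kappa(Uh)$ according to whether the box removed by $U$ lies outside or inside $\kappa$:
\[H_\kappa(Uh)(v)=\sum_{a\ne a'}(h_a+h_{a'})v_av_{a'}+\sum_a|A(\kappa,a)|\,h_av_a^2+\sum_{b\in R(\kappa)}K_b(v).\]
The first sum, over ordered pairs, equals $2\ell(v)\sum_av_a-2\sum_ah_av_a^2$. So \eqref{eq:two} gives
\begin{equation}\label{eq:up}
H_\kappa(Uh)(v)=2\ell(v)\sum_av_a+\sum_{b\in R(\kappa)}K'_b(v),\qquad K_b'(v)=K_b(v)-\sum_{a>b}h_av_a^2.
\end{equation}

\emph{Case 1: $\ell\ne0$.} Row $b$ of $H_{\kappa-b}(h)$ has off-diagonal entries $h_a$ for $a\not>b$, and diagonal entry $\sum_{a>b}h_a$. Writing $t$ for the coordinate indexed by $b$, we obtain
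\[H_{\kappa-b}(h)\bigl((v_a)_{a\not>b},\,t\bigr)-\sum_{a>b}h_a(t-v_a)^2=K_b'(v)+2t\ell(v),\]
an identity of quadratic forms in $(v,t)$. The right side therefore has Lorentzian signature. Lemma~\ref{lem:linear}(c), applied to the vector with $v=0$ and $t=1$, gives $K_b'\le0$ on $\ker\ell$. The same lemma with $u=\ones$ gives $H_\kappa(g)\le0$ on $\ker\ell$. By \eqref{eq:up}, $H_\kappa(\gamma g+Uh)\le0$ on this hyperplane.

\emph{Case 2: $\ell=0$.} Now all $h_a$ vanish, $H_\kappa(g)=0$ and $H_\kappa(Uh)=\sum_bK_b$. Each $K_b$ has Lorentzian signature, so it suffices to show that any two nonzero matrices $K_b$ and $K_{b'}$ are positive multiples of one another. Note that $K_b$ contains all the nonzero entries of $H_{\kappa-b}(h)$.

Put $\rho=\kappa-b-b'$ and $M=H_\rho(Dh)$. Row $b'$ of $M$ sums to $K_b(\ones)>0$, and row $b$ sums to $K_{b'}(\ones)>0$. Also $M_{bb'}=\sum_ah_a=0$. By Lemma~\ref{lem:linear}(b), row $b'$ is $\tau$ times row $b$ for some $\tau>0$. It follows that $M_{bb}=M_{b'b'}=0$. But $M_{b'b'}$ is the sum of all entries of $K_b$ in the rows $a>b'$. Hence $K_b$, and likewise $K_{b'}$, is supported on $A'=A(\rho)\setminus\{b,b'\}$.

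Fix $a\in A'$. The matrix $H_{\rho+a}(h)$ has entry $h_a=0$ in position $(b,b')$, so its rows $b'$ and $b$ are linearly dependent. They are nonnegative, with sums $M_{b'a}=\tau M_{ba}$ and $M_{ba}$. Thus row $b'$ is again $\tau$ times row $b$. This says that
\[h(\kappa-b+a+a')=\tau\,h(\kappa-b'+a+a')\qquad(a'\in A',\ a'\ne a),\]
so $K_b$ and $\tau K_{b'}$ agree off the diagonal. Their row sums at $a$ are $M_{b'a}$ and $\tau M_{ba}$, which also agree. Therefore $K_b=\tau K_{b'}$.
\end{proof}

\subsection{Contraction and Symbols}

For a rectangle $\Pi$ and $m\ge1$, define $\tr_\Pi:\Lambda^{\otimes(m+2)}\to\Lambda^{\otimes m}$ by
\[(\tr_\Pi F)(\kappa)=\sum_{\rho\subseteq\Pi}F(\kappa,\rho,\rho^\vee).\]
The main theorem of this section is a discrete counterpart of Pr\'ekopa's theorem that marginals of log-concave functions are log-concave. The identity \eqref{eq:bochner} in its proof is modelled on the integration by parts in the $L^2$ approach to that theorem \cite{BL,CE}.

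\begin{theorem}\label{thm:trace}
If $F$ is Schur-Lorentzian, then so is $\tr_\Pi F$.
\end{theorem}
\begin{proof}
Put $f=\tr_\Pi F$ and $d=\deg F-|\Pi|$. We may assume $d\ge2$. By Theorem~\ref{thm:dense} we may also assume that $F$ has full support. Then $f$ has full support and satisfies (S), so we fix $\kappa$ of size $d-2$ and prove (H). By Lemma~\ref{lem:restrict} we may discard the terms of $F$ whose last two components are not both inside $\Pi$.

Let $\Gamma$ be the connected graph on the partitions inside $\Pi$ in which two partitions are adjacent when they differ by one box. Write $|\Gamma|$ for its number of vertices and $\Gamma(\rho)$ for the set of neighbors of $\rho$. The boxes of $\Pi$ addable to $\rho$ correspond to the larger neighbors of $\rho$, and those addable to $\rho^\vee$ correspond to the smaller ones. So the Hessian of $F$ at $(\kappa,\rho,\rho^\vee)$ gives a form $Q_\rho$ of Lorentzian signature on $W\oplus\RR^{\Gamma(\rho)}$, where $W=\RR^{A(\kappa)}$. The restrictions of these forms to $W$ add up to $H_\kappa(f)$.

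For a real function $\phi$ on the vertices of $\Gamma$, let $\nabla_\rho\phi=(\phi_{\rho'}-\phi_\rho)_{\rho'\in\Gamma(\rho)}$. We claim that, for $v\in W$,
\begin{equation}\label{eq:bochner}
\sum_\rho Q_\rho(v+\nabla_\rho\phi)=H_\kappa(f)(v)+\sum_{\substack{\mu\subset\lambda\subseteq\Pi\\|\lambda/\mu|=2}}F(\kappa,\lambda,\mu^\vee)\,E_{\mu\lambda}(\phi),
\end{equation}
where every $E_{\mu\lambda}(\phi)$ is nonnegative.

We first treat the mixed terms. For an edge $\mu\subset\lambda$ of $\Gamma$, with $e_\lambda$ and $e_\mu$ the corresponding basis vectors,
\begin{equation}\label{eq:edge}
Q_\mu(v,e_\lambda)=\sum_{a\in A(\kappa)}v_aF(\kappa+a,\lambda,\mu^\vee)=Q_\lambda(v,e_\mu).
\end{equation}
These two numbers are multiplied by $\phi_\lambda-\phi_\mu$ and $\phi_\mu-\phi_\lambda$, so the mixed terms cancel.

Each term quadratic in $\phi$ carries a coefficient $F(\kappa,\lambda,\mu^\vee)$ as in \eqref{eq:bochner}. This coefficient occurs in $Q_\rho$ exactly when $\mu\subseteq\rho\subseteq\lambda$. If $\lambda/\mu$ is a domino, there is one intermediate partition $\rho$, and the contributions from $\mu$, $\lambda$ and $\rho$ are
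\[E_{\mu\lambda}=(\phi_\rho-\phi_\mu)^2+(\phi_\rho-\phi_\lambda)^2+2(\phi_\lambda-\phi_\rho)(\phi_\mu-\phi_\rho)=(\phi_\lambda+\phi_\mu-2\phi_\rho)^2.\]
Otherwise there are two intermediate partitions $\rho,\rho'$, and
\begin{align*}
E_{\mu\lambda}&=2(\phi_\rho-\phi_\mu)(\phi_{\rho'}-\phi_\mu)+2(\phi_\rho-\phi_\lambda)(\phi_{\rho'}-\phi_\lambda)\\
&\qquad+2(\phi_\lambda-\phi_\rho)(\phi_\mu-\phi_\rho)+2(\phi_\lambda-\phi_{\rho'})(\phi_\mu-\phi_{\rho'})\\
&=2(\phi_\lambda+\phi_\mu-\phi_\rho-\phi_{\rho'})^2.
\end{align*}
This proves the claim.

Suppose now that $H_\kappa(f)$ is positive definite on a plane $W'\subseteq W$. The form $Q=\bigoplus_\rho Q_\rho$ has at most $|\Gamma|$ positive eigenvalues. The vectors $(v+\nabla_\rho\phi)_\rho$ with $v\in W'$ make up a subspace of dimension $2+(|\Gamma|-1)$, and $Q\ge0$ on it by \eqref{eq:bochner}. By Lemma~\ref{lem:linear}(a), some nonzero vector of this subspace is $Q$-orthogonal to every vector. For this vector, \eqref{eq:bochner} forces $v=0$. Pairing it with $\ones\in W$ in the summand indexed by $\rho$ gives
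\[\sum_{\rho'\in\Gamma(\rho)}Q_\rho(\ones,e_{\rho'})\,(\phi_{\rho'}-\phi_\rho)=0\qquad\text{for every }\rho.\]
The weights here are positive by \eqref{eq:edge}. So every neighbor of a vertex where $\phi$ is largest has the same value, and $\phi$ is constant. Our vector is therefore zero, a contradiction.
\end{proof}

As a consequence we get a symbol criterion for linear operators, analogous to \cite[Theorem 3.2]{BH}.

\begin{corollary}\label{cor:symbol}
Let $V\subset\Lambda^{\otimes k}$ be the span of the $s_\lambda$ with all components of $\lambda$ inside $\Pi$, and let $T:V\to\Lambda^{\otimes r}$ be linear. Suppose that
\[\Symb(T)=\sum_\lambda s_{\lambda^\vee}\otimes T(s_\lambda)\]
is Schur-Lorentzian. Then, for $m+r\ge1$, the map $\mathrm{id}\otimes T$ sends Schur-Lorentzian elements of $\Lambda^{\otimes m}\otimes V$ to Schur-Lorentzian functions.
\end{corollary}
\begin{proof}
The function $(\mathrm{id}\otimes T)f$ is obtained from $f\otimes\Symb(T)$ by $k$ contractions. Apply Lemma~\ref{lem:tensor} and Theorem~\ref{thm:trace}.
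\end{proof}

For example, extracting the coefficient of $s_\mu$ in one factor has symbol $s_{\mu^\vee}$, so it preserves Schur-Lorentzian functions.

\section{Littlewood--Richardson Coefficients}\label{sec:LR}

\subsection{Schubert Numbers of Irreducible Varieties}

Let $\Gr(k,r)$ be the Grassmannian of $k$-planes in $\CC^r$, with tautological subbundle $\mathcal S$. Its Schubert class $\sigma_\lambda$ is the Schur polynomial $s_\lambda$ in the Chern roots of $\mathcal S^*$, and it vanishes unless $\lambda\subseteq((r-k)^k)$. On a product of $m$ Grassmannians, the Schubert classes are indexed by shapes.

\begin{theorem}\label{thm:geometry}
Let $X$ be an irreducible complex projective variety of dimension $d$, and let $\Phi:X\to Y$ be a morphism to a product of Grassmannians. Then
\[f_X=\sum_{|\lambda|=d}\Bigl(\int_X\Phi^*\sigma_\lambda\Bigr)s_\lambda\]
is Schur-Lorentzian.
\end{theorem}

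We realize each Hessian as an intersection matrix of divisors on a surface. These divisors need not be nef, but the Hodge index theorem does not require them to be.

\begin{proof}
After resolving singularities, we may assume that $X$ is smooth. The coefficients of $f_X$ are nonnegative by Kleiman's transversality theorem \cite{Kl}. Let $\eta$ be the sum of the classes $\sigma_1$ of the factors of $Y$. The Pieri rule gives $D^jf_X(\lambda)=\int_X\Phi^*(\eta^j\sigma_\lambda)$. The class $\eta$ is a hyperplane class of $Y$, and we may adjoin the ambient projective space as one more Grassmannian factor. Then $H_\kappa(D^jf_X)$ is a principal submatrix of the Hessian at $(\kappa,(j))$ for the enlarged morphism. It therefore suffices to prove, for every $\Phi$, that $H_\kappa(f_X)$ has Lorentzian signature when $|\kappa|=d-2$. We may assume $\sigma_\kappa\ne0$, since otherwise this matrix vanishes.

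\emph{Step 1: the divisors.} Suppose first that $Y=\Gr(k,r)$. Fix a complete flag $\CC^1\subset\dots\subset\CC^r$, and consider the Kempf--Laksov resolution \cite{KL}
\[Z=\{V_1\subset\dots\subset V_k:\ \dim V_i=i,\ V_i\subseteq\CC^{r-k+i-\kappa_i}\},\qquad \pi(V_\bullet)=V_k.\]
It is a tower of projective bundles, hence smooth and irreducible, of dimension $\dim Y-|\kappa|$. Put $x_i=-c_1(V_i/V_{i-1})$ and $\delta=(k-1,\dots,0)$. Inside the bundle of complete flags in $\mathcal S$, the variety $Z$ is cut out by the successive vanishing of the maps $V_i/V_{i-1}\to\CC^r/\CC^{r-k+i-\kappa_i}$, and has class $x^{\kappa+\delta}$. Pushforward from that flag bundle is antisymmetrization followed by division by the Vandermonde determinant \cite[Chapter 4]{FPr}. Hence
\begin{equation}\label{eq:gysin}
\pi_*(x^\gamma)=\det\bigl(x_i^{\kappa_j+\gamma_j+\delta_j}\bigr)\big/\det\bigl(x_i^{\delta_j}\bigr).
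\end{equation}

For $a\in A(\kappa)$ in row $i$, let $y_a$ be the sum of the $x_j$ with $j\le k$ and $\kappa_j=\kappa_i$. Row $i$ is the first row of this block of equal rows, and the sum is empty if $i=k+1$. Raising an exponent in any later row of the block creates two equal columns in the numerator of \eqref{eq:gysin}. This remains true if an exponent in a different block is also raised. Thus
\[\pi_*(y_a)=\sigma_{\kappa+a},\qquad \pi_*(y_ay_b)=\sigma_{\kappa+a+b}\quad(a\ne b),\qquad \sum_ay_a=\pi^*\eta.\]
For a general $Y$, take $Z$ to be the product of these resolutions. The same three formulas hold. They imply
\[\pi_*(y_a^2)=\eta\,\sigma_{\kappa+a}-\sum_{b\in A(\kappa)\setminus\{a\}}\sigma_{\kappa+a+b}=\sum_{c\in A(\kappa,a)}\sigma_{\kappa+a+c}.\]
Consequently $H_\kappa(f_X)_{ab}=\int_X\Phi^*\pi_*(y_ay_b)$ for all $a,b\in A(\kappa)$, including $a=b$.

\emph{Step 2: the surface.} Let $G$ be the product of general linear groups acting transitively on $Y$, and let
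\[I=\{(g,x,z)\in G\times X\times Z:\ \Phi(x)=g\,\pi(z)\}.\]
The projection $I\to X\times Z$ is a fiber bundle whose fibers are cosets of parabolic subgroups. These are connected, so $I$ is smooth and irreducible, of dimension $\dim G+2$. By generic smoothness, the projective morphism $I\to G$ is smooth over a dense open set $G^\circ$. Its fiber $S$ over $g\in G^\circ$ is the transverse fiber product of $\Phi$ and $g\pi$. Thus $S$ is a smooth projective surface, possibly empty or disconnected, and Step 1 gives
\[H_\kappa(f_X)_{ab}=\int_Sy_ay_b.\]

If $S$ is empty, we are done. Otherwise the preimage $I^\circ$ of $G^\circ$ is connected, and $I^\circ\to G^\circ$ is a topological fiber bundle by Ehresmann's theorem. Its monodromy therefore permutes the connected components of $S$ transitively, so these components are homologous in $I^\circ$. The classes $y_a$ are defined on all of $I$, and hence have the same intersection matrix on every component. It follows that $H_\kappa(f_X)$ is a positive multiple of an intersection matrix of divisors on a connected smooth projective surface. By the Hodge index theorem it has Lorentzian signature.
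\end{proof}

\subsection{Okounkov's Conjecture in Root Directions}

We set $c^\nu_{\lambda\mu}=0$ if one of $\lambda,\mu,\nu\in\ZZ^n$ is not a partition.

\begin{theorem}\label{thm:okounkov}
For every rectangle $\Pi$, the function
\[L_\Pi=\sum_{\lambda,\mu,\nu\subseteq\Pi}c^{\nu}_{\lambda\mu}\;s_\lambda\otimes s_\mu\otimes s_{\nu^\vee}\]
is Schur-Lorentzian. Consequently, if $(\alpha,\beta,\gamma)\in\ZZ^{3n}$ has exactly two nonzero entries, each equal to $\pm1$, then for all $\lambda,\mu,\nu\in\ZZ^n$ the sequence
\[t\longmapsto c^{\nu+t\gamma}_{\lambda+t\alpha,\,\mu+t\beta}\qquad(t\in\ZZ)\]
is log-concave and has no internal zeros.
\end{theorem}
\begin{proof}
Let $\Pi=(w^n)$ and $X=\Gr(n,n+w)$. Then $c^\nu_{\lambda\mu}=\int_X\sigma_\lambda\sigma_\mu\sigma_{\nu^\vee}$, so the first assertion is Theorem~\ref{thm:geometry} for the diagonal $X\to X^3$.

If the entries of $\alpha+\beta-\gamma$ do not sum to zero, the sequence has at most one nonzero term. Otherwise, passing from $\nu$ to $\nu^\vee$ turns the direction into one of the form $e_i-e_j$. For any finite range of $t$, choose $w$ large enough and apply Corollary~\ref{cor:roots} to $L_\Pi$.
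\end{proof}

The skew Kostka number $K_{\lambda/\mu,\alpha}$ equals $c^{(\beta+\alpha,\mu)}_{\beta,\lambda}$ when the parts of $\beta$ are large and far apart. So Theorem~\ref{thm:okounkov} contains the root-direction inequalities for Kostka and skew Kostka numbers in \cite{HMMS,ND,Zh}. The Hessians say more than \eqref{eq:main}, since each diagonal entry counts a vertical domino as well as a horizontal one.

\begin{example}
In $s_{21}^2=s_{42}+s_{411}+s_{33}+2s_{321}+s_{3111}+s_{222}+s_{2211}$, write $c^\nu$ for the coefficient of $s_\nu$. Removing two boxes from $(3,3,2)$ gives $(c^{321})^2\ge c^{222}c^{33}$, which is the transpose of an instance of \eqref{eq:main}. By Theorem~\ref{thm:operations} below, $s_{21}^2$ is itself Schur-Lorentzian. Its Hessian at $(2,2)$ gives the stronger bound
\[(c^{321})^2\ge(c^{42}+c^{33})(c^{222}+c^{2211}),\]
in which both sides equal $4$.
\end{example}

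\begin{corollary}
Fix a Grassmannian $X$, an integer $m\ge3$ and a degree $e\ge0$. The genus zero Gromov--Witten invariants $\langle\sigma_{\lambda^1},\dots,\sigma_{\lambda^m}\rangle_e$ are the coefficients of a Schur-Lorentzian function. In particular, the quantum Littlewood--Richardson coefficients of degree $e$ satisfy \eqref{eq:main}.
\end{corollary}
\begin{proof}
The invariants are the integrals of pulled-back Schubert classes over the space of stable maps $\overline M_{0,m}(X,e)$ \cite{FP}. This is an irreducible projective variety \cite{KP}. Apply Theorem~\ref{thm:geometry} to its evaluation map, and then Corollary~\ref{cor:roots}.
\end{proof}

\subsection{Symmetric Function Operations}

The function $L_\Pi$ is also the symbol of the basic operations on $\Lambda$. The contraction theorem lets us apply these to all Schur-Lorentzian functions, whether or not they come from varieties.

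\begin{theorem}\label{thm:operations}
Each of the following operations preserves Schur-Lorentzian functions:
\begin{enumerate}[(i)]
\item applying $\omega$ to one tensor factor;
\item applying the coproduct $s_\nu\mapsto\sum c^\nu_{\lambda\mu}s_\lambda\otimes s_\mu$ to one factor;
\item multiplying two factors together;
\item taking the Hall inner product of one factor with a skew Schur function.
\end{enumerate}
In particular, the Schur-Lorentzian elements of $\Lambda$ include all skew Schur functions, and are closed under $\omega$, products, and the skewing operators $s_{\nu/\mu}^\perp$.
\end{theorem}
\begin{proof}
Part (i) was noted after Definition~\ref{def:SL}. For the rest we use Corollary~\ref{cor:symbol} with $\Pi=(w^n)$, where $n$ and $w$ exceed the degrees and sizes involved. Up to the order of the factors, the symbol of the coproduct is $L_\Pi$. This proves (ii).

For (iii), our choice of $n$ allows us to use the map $s_\lambda\otimes s_\mu\mapsto\sum_{\ell(\nu)\le n}c^\nu_{\lambda\mu}s_\nu$. Its symbol is
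\[P=\sum_{\lambda,\mu\subseteq\Pi,\ \ell(\nu)\le n}c^\nu_{\lambda\mu}\;s_{\lambda^\vee}\otimes s_{\mu^\vee}\otimes s_\nu.\]
Let $\nu^*$ be the complement of $\nu$ in $\Pi'=((2w)^n)$. Dualizing representations of $\GL_n$ gives $c^\nu_{\lambda\mu}=c^{\nu^*}_{\lambda^\vee\mu^\vee}$. Hence $P$ consists of the terms of $L_{\Pi'}$ whose first two components lie in $\Pi$. It is Schur-Lorentzian by Lemma~\ref{lem:restrict}.

Finally, the symbol of $\langle-,s_{\nu/\mu}\rangle$ is $\sum_\lambda c^\nu_{\lambda\mu}s_{\lambda^\vee}$. It is obtained from $P$ by extracting the coefficient of $s_{\mu^\vee}\otimes s_\nu$, which proves (iv). For the last sentence, products are covered by Lemma~\ref{lem:tensor} and (iii), skewing is (ii) followed by (iv), and $s_{\nu/\mu}=s_\mu^\perp s_\nu$.
\end{proof}

\begin{corollary}
If $p$ is a Lorentzian polynomial of degree $d$, then $\sum_{\lambda\vdash d}\bigl(s_\lambda(\partial)p\bigr)s_\lambda$ is Schur-Lorentzian. In particular, $\lambda\mapsto s_\lambda(\partial)p$ is log-concave along root directions.
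\end{corollary}
\begin{proof}
Write $p=\sum c_\alpha x^\alpha/\alpha!$, and multiply together all the factors of the function in Example~\ref{ex:basic}(b). The coefficient of $s_\lambda$ in the result is $\sum_\alpha K_{\lambda\alpha}c_\alpha=s_\lambda(\partial)p$.
\end{proof}

For instance, $p$ may be the volume polynomial of any collection of convex bodies. One then obtains inequalities of Alexandrov--Fenchel type among Schur polynomials in those bodies.

\section{An Elementary Proof for Normalized Skew Schur Polynomials}\label{sec:pieri}

This section is independent of Section~\ref{sec:LR}. We check by hand that the symbol of the branching rule is Schur-Lorentzian.

\begin{lemma}\label{lem:pieri}
Let $T(s_\lambda)=\sum_\mu s_\mu\otimes s_{(|\lambda/\mu|)}$, where the sum is over all $\mu$ such that $\lambda/\mu$ is a horizontal strip. For every rectangle $\Pi$, the symbol of $T$ is Schur-Lorentzian.
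\end{lemma}
\begin{proof}
We apply Theorem~\ref{thm:local}. Only shapes $\kappa=(\lambda^\vee,\mu,(k))$ with $\mu\subseteq\lambda\subseteq\Pi$ can be contained in a member of the support. Put $\theta=\lambda/\mu$ and $j=|\theta|-k=|\Pi|-|\kappa|$. The relevant ways of adding a box to $\kappa$ are three kinds of \emph{moves}: deleting a minimal box of $\theta$ by enlarging $\mu$, deleting a maximal box of $\theta$ by shrinking $\lambda$, and \emph{passing}, which increases $k$.

Call a column of $\theta$ \emph{long} if it has at least two boxes. Let the \emph{excess} $e$ be $|\theta|$ minus the number of nonempty columns. Call a move \emph{useful} if it deletes a box from a long column, thereby lowering $e$ by one. The top box of the leftmost long column is minimal, and the bottom box of the rightmost long column is maximal. So useful moves exist whenever $e>0$, and $\kappa$ is contained in a member of the support exactly when $e\le j$.

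We check (S) for $j\ge3$. If $e\le j-2$, the pass is adjacent to every other move. If $e=j-1$, each useful move is adjacent to each move that is not useful, and both kinds exist. If $e=j$, the vertices are the useful moves, and those in different columns are adjacent. Should they all lie in one column, it is the only long column. It then has $e+1\ge4$ boxes, and the moves at its two ends are adjacent.

We check (H), so let $j=2$. Use the same letter for a move and for its coordinate. By \eqref{eq:paths}, the Hessian is a sum over the sequences of two moves that turn $\theta$ into a horizontal strip. A sequence $(x,y)$ contributes $xy$ if $y$ was available from the start, and $x^2$ otherwise.

\emph{Case $e=0$.} The only pairs of moves that fail are the two ways $x,y$ of deleting a row with a single box. Writing $z$ for the sum of all the moves, the Hessian is $z^2-\sum(x+y)^2$, with one square for each such row.

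\emph{Case $e=1$.} There is one long column, and it has two boxes. Let $a$ and $b$ delete its top and bottom box, and let $z$ be the sum of the other moves. Suppose that $a$ makes $r$ new moves available and $b$ makes $s$. If the right neighbor of the top box lies in $\theta$, it becomes minimal after $a$. If not, the top box becomes maximal after $b$. Likewise, either the left neighbor of the bottom box becomes maximal after $b$, or the bottom box becomes minimal after $a$. Hence $r+s=2$, and the Hessian is
\[2(a+b)z+2ab+ra^2+sb^2=(a+b)(2z+ra+sb).\]

\emph{Case $e=2$.} Both moves must be useful. If the long columns form a single column of three boxes, or a $2\times2$ square, then there are two useful moves $a,b$ at the start and the Hessian is $(a+b)^2$. Otherwise there are two long columns of two boxes, each with a minimal top box and a maximal bottom box. The Hessian is then $2(a+b)(a'+b')$.

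In each case the form has Lorentzian signature.
\end{proof}

\begin{theorem}\label{thm:specialize}
If $f\in\Lambda$ is Schur-Lorentzian, then $N\bigl((s_\mu^\perp f)(x_1,\dots,x_n)\bigr)$ is Lorentzian for every partition $\mu$ and every $n$. In particular, $N(f(x_1,\dots,x_n))$ and $N(s_{\lambda/\mu}(x_1,\dots,x_n))$ are Lorentzian.
\end{theorem}
\begin{proof}
Apply the map $T$ of Lemma~\ref{lem:pieri} to $f$ a total of $n$ times, always in the first factor, and then extract the coefficient of $s_\mu$ in that factor. By Corollary~\ref{cor:symbol}, the result is Schur-Lorentzian. A chain of horizontal strips is a semistandard tableau, so the result equals
\[\sum_\alpha\Bigl(\sum_\lambda f(\lambda)K_{\lambda/\mu,\alpha}\Bigr)s_{(\alpha_1)}\otimes\dots\otimes s_{(\alpha_n)}.\]
The inner sum is the coefficient of $x^\alpha$ in $s_\mu^\perp f$. Now use parts (b) and (a) of Example~\ref{ex:basic}.
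\end{proof}

The conclusion for $s_\lambda$ is due to \cite{HMMS}, and for $s_{\lambda/\mu}$ to \cite{ND,Zh}. What is new here is the proof, and the extension to all Schur-Lorentzian $f$.

\section{Nonresults: Converses, Other Directions and Duality}\label{sec:nonresults}

\subsection{Two Limitations}

A Schur positive function with Lorentzian normalization need not be Schur-Lorentzian. Consider
\[g=s_{31}+s_{22}+s_{211}+s_{1111}=m_{31}+2m_{22}+4m_{211}+9m_{1111}.\]
Then $N(g)$ passes the test for quartics in \cite[Section 4.3]{CQ}. However, $\omega g$ is the function of Example~\ref{ex:basic}(d), so $g$ is not Schur-Lorentzian.

Corollary~\ref{cor:roots} does not extend to arbitrary directions. This follows from \cite{CDW}, but there is also a small example. For $\Pi=(2,2)$, the function $\sum_{\lambda\subseteq\Pi}s_\lambda\otimes\omega(s_{\lambda^\vee})$ is Schur-Lorentzian, being obtained from $s_{22}$ by the coproduct and $\omega$. Its support contains $((2,2),\emptyset)$ and $(\emptyset,(2,2))$, but not their midpoint $((1,1),(1,1))$.

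\subsection{Complementation Does Not Preserve Realizability}

A cohomology class of a Grassmannian is \emph{realizable over $\mathbb Q$} if a positive multiple of it is the class of an irreducible subvariety. Coskun and Ross \cite[Section 1]{CR} asked whether $\sum a_\lambda\sigma_\lambda$ is realizable over $\mathbb Q$ exactly when $\sum a_\lambda\sigma_{\lambda^\vee}$ is, as they found in codimension at most three. This fails in codimension four.

\begin{proposition}
In $\Gr(3,7)$, the class $\sigma_4+\sigma_{31}+\sigma_{22}+\sigma_{211}$ is the class of an irreducible subvariety. The complementary class is not realizable over $\mathbb Q$.
\end{proposition}
\begin{proof}
If $X$ realized a multiple of the complementary class, then $f_X$ would be a positive multiple of the function in Example~\ref{ex:basic}(d). This contradicts Theorem~\ref{thm:geometry}.

For the first claim we use a construction of the kind employed in \cite{CR}. Fix a $3$-plane $E\subset\CC^7$, and let $B=\PP(E)\times\Gr(2,\CC^7/E)$. Let $X_0\subset B$ be the closure of the graph of the rational map $\Gr(2,4)\dashrightarrow\PP^2$ given by three general linear forms in the Pl\"ucker coordinates. The preimages of a general line and a general point have classes $\sigma_1$ and $\sigma_1^2$. Therefore
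\[[X_0]=\sigma_2\otimes1+\sigma_1\otimes\sigma_1+1\otimes(\sigma_2+\sigma_{11}).\]
Consider the Grassmann bundle over $B$ whose fiber at $(\ell,W/E)$ consists of the $3$-planes $V$ with $\ell\subset V\subset W$. A general $V$ in any fiber satisfies $V\cap E=\ell$ and $V+E=W$. Hence the restriction of this bundle to any irreducible subvariety of $B$ maps birationally onto its image in $\Gr(3,7)$. For a Schubert variety of class $\sigma_i\otimes\sigma_\mu$, the image is a Schubert variety of class $\sigma_{(i+2,\mu_1,\mu_2)}$. By linearity of pullback and pushforward, the image for $X_0$ has the stated class.
\end{proof}

\section{Conclusion and Future Directions}

We have shown that Okounkov's conjecture holds in every root direction, and that the conflict between symmetric function operations and the Lorentzian property disappears in the Schur basis. Several questions remain.

Theorem~\ref{thm:okounkov} still uses the Hodge index theorem for surfaces. If $L_\Pi$ could be written as a contraction of functions as simple as the one in Lemma~\ref{lem:pieri}, perhaps by means of hives or puzzles, then \eqref{eq:main} would have an elementary proof. It would also be useful to characterize equality in \eqref{eq:main}. For Kostka numbers, the sum of squares in \eqref{eq:bochner} is a natural place to begin.

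Finally, the identity \eqref{eq:bochner} involves only the intervals of rank two in Young's lattice. This suggests looking for a weighted version on Bruhat order, with the aim of obtaining inequalities among the Schubert structure constants of arbitrary flag varieties.

\end{document}
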